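\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}_2}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\RM}{\mathcal{R}}
\newcommand{\wt}{\widetilde}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The cohomology ring of O'Grady's $6$--dimensional example}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the integral cohomology ring of irreducible holomorphic symplectic manifolds of type OG6, together with its Hodge structure. The cup product is governed by the $135$ Lagrangian subspaces of $\F^6$.
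\end{abstract}

\maketitle

\section{Introduction}

In this paper we compute the cohomology ring, with integer coefficients, of the irreducible holomorphic symplectic (IHS) sixfolds discovered by O'Grady \cite{OG}.

Recall that the second cohomology $\Lambda=H^2(X,\Z)$ of an IHS manifold $X$ carries the Beauville--Bogomolov form $q$. For $X$ of type OG6, Rapagnetta \cite{Ra} proved that $\Lambda\cong U^3\oplus\langle-2\rangle^2$ and $\int a^6=60q(a)^3$. Mongardi, Rapagnetta and Sacc\`a \cite{MRS} found the Hodge numbers by means of a rational double covering of K3$^{[3]}$--type. In particular the odd Betti numbers vanish, $b_4=199$ and $b_6=1504$. Green, Kim, Laza and Robles \cite{GKLR} refined this to the decomposition of the cohomology under the Looijenga--Lunts--Verbitsky (LLV) algebra, and motivic refinements are given in \cite{Fl}, \cite{FF1}.

These results describe the rational cohomology as a module over $H^2$. They give neither the products of classes of degree $4$ nor the lattices $H^4(X,\Z)$ and $H^6(X,\Z)$. The integral ring is known for Hilbert schemes of K3 surfaces \cite{LS}, \cite{QW}, \cite{Ma1} and for generalized Kummer fourfolds \cite{KM}. We determine it for OG6, beginning with rational coefficients. On $\wedge^2\Lambda$ we use the form $q(b\wedge c)=q(b)q(c)-(b,c)^2$ and the contraction $\iota_a(b\wedge c)=(a,b)c-(a,c)b$.

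\begin{thm}\label{rational}
Let $X$ be of type OG6. There are decompositions of Hodge structures
\[
H^4(X,\Q)=\Sym^2\Lambda_\Q\oplus\wedge^2\Lambda_\Q\oplus\bigoplus_\kappa\Q\gamma_\kappa,\qquad
H^6(X,\Q)=\Lambda\cdot H^4(X,\Q)\oplus\bigoplus_{j=1}^{240}\Q p_j,
\]
where $\kappa$ runs over the $135$ Lagrangian subspaces of the symplectic space $\F^6$, with the following properties. For $a\in\Lambda$ and $\psi\in\wedge^2\Lambda$,
\[
\int a^6=60q(a)^3,\quad \int a^2\psi^2=q(a)q(\psi)-2q(\iota_a\psi),\quad \int a^2\gamma_\kappa^2=2q(a),\quad \int p_j^2=-1,
\]
and
\[
\int\gamma_{\kappa_1}\gamma_{\kappa_2}\gamma_{\kappa_3}=2\quad\text{if $\kappa_1,\kappa_2,\kappa_3$ are the three Lagrangians containing an isotropic plane.}
\]
Every other monomial in $a$, $\psi$, the $\gamma_\kappa$ and the $p_j$ has integral zero. The ring $H^*(X,\Q)$ is the free commutative algebra on $\Lambda_\Q$, $\wedge^2\Lambda_\Q$, the $\gamma_\kappa$ and the $p_j$, modulo the kernel of the pairing $\int xy$.
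\end{thm}

To describe the integral classes we need some notation. Take for $X$ O'Grady's resolution, and let $Y$ be its rational double covering of K3$^{[3]}$--type, with involution $\tau$. The manifold $Y$ contains $256$ projective spaces $\P_i\cong\P^3$. The fixed locus of $\tau$ on their blow up is the Kummer manifold $\Delta$ of an abelian fourfold, with exceptional divisors $P_i\cong\P_i$. The covering and the exceptional divisor of $X$ give maps
\[
t:H^*(Y)\to H^*(X),\qquad \sigma:H^{*-2}(\Delta)\to H^*(X).
\]
We also use a group $\Gamma$ of monodromy operators acting through $\mathrm{Spin}_7(\Z)$, and a monodromy involution $s$ which exchanges the generators $e,f$ of the summands $\langle-2\rangle$ of $\Lambda$. Finally, $c(y)\in H^4(Y,\Z)$ is a second Chern class attached to $y\in H^2(Y,\Z)$ in Lemma \ref{theta}, and $\eta\in H^6(X,\Q)$ is the class of square $2$ given by \eqref{eta}.

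\begin{thm}\label{integral}
The ring $H^*(X,\Z)$ has no torsion. It is the following subring of the ring in Theorem \ref{rational}.
\begin{enumerate}
\item $H^4(X,\Z)$ consists of the classes $\frac12t(y)+\frac12\sigma(z)$, where $y\in H^4(Y,\Z)^\tau$ and $z\in H^2(\Delta,\Z)$ satisfy $\deg y|_{\P_i}=\deg z|_{P_i}$ for all $i$.
\item Let $M$ be spanned by $t(H^6(Y,\Z))$, by $\sigma(H^4(\Delta,\Z))$, and by the $\Gamma$--orbits of the classes $s\,t(y_1c(y_2))$ with $y_1,y_2\in H^2(Y,\Z)$ orthogonal to $f$. Then $M$ has index $2$ in $H^6(X,\Z)$, and
\[
H^6(X,\Z)=M\cup\Big\{x\in M^*\ \Big|\ \int x\eta\notin\Z,\ \int x^2\in2\Z\Big\}.
\]
\item $H^8(X,\Z)$ and $H^{10}(X,\Z)$ are the duals of $H^4(X,\Z)$ and $\Lambda$.
\end{enumerate}
\end{thm}

The maps $t$, $\sigma$, $s$ and the action of $\Gamma$ are written down in terms of the generators of Theorem \ref{rational}, signs included, in Propositions \ref{formulas} and \ref{swap}. The integral cohomology of $Y$ and of $\Delta$ is known. Hence the two theorems determine the ring $H^*(X,\Z)$ and its Hodge structure. The Hodge diamond is obtained from them by counting dimensions, although this is not a new proof of it, since we use \cite{MRS} and \cite{GKLR}.

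Smith theory has been applied to integral cohomology of quotients by Menet \cite{Me}, and the idea of producing integral classes by monodromy is used in \cite{KM}. The coverings $Y$ are also studied by Floccari and Fu \cite{FF2}. We compute their second cohomology directly because we need specific coordinates.

The paper is organized as follows. Section \ref{covering} recalls the covering and the monodromy. Section \ref{lattice} describes the cohomology of $Y$. Theorem \ref{rational} is proved in Section \ref{ring}. In Section \ref{smith} we find $H^4(X,\Z)$ and measure the part of $H^6(X,\Z)$ that does not come from the covering. In Section \ref{middle} we compute $s$ and finish the proof of Theorem \ref{integral}.

\subsection*{Notations}
The dual of a lattice $N$ is $N^*$. We denote by $\RM_k$ the space of polynomial functions of degree at most $k$ on $\F^8$. For $k=1,\dots,5$ its dimension is $9,37,93,163,219$. The \emph{leading term} of an element of $\RM_k$ is its image in $\RM_k/\RM_{k-1}=\wedge^k(\F^8)^*$. Pull backs under blow ups and projective bundles are usually omitted.

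\section{The double covering}\label{covering}

Let $A$ be an abelian surface and let $X\to K=K_{(2,0,-2)}(A)$ be O'Grady's resolution. We recall some facts from \cite{Ra} and \cite{MRS}. We have
\[
\Lambda=\Lambda_0\oplus\Z e,\qquad \Lambda_0=H^2(K,\Z)=H^2(A,\Z)\oplus\Z f,\qquad q(e)=q(f)=-2,
\]
where $2e$ is the class of the exceptional divisor. The singular locus of $K$ is $T/\pm1$, with $T=A\times A^\vee$. The group $G=T[2]$ acts on $X$, and by translations on $T/\pm1$. The fiber over $i\in G$ is a Lagrangian quadric threefold $Q_i$, with $Q_i^2=-4$. If $h$ and $\ell$ are the classes of a hyperplane section and of a line of $Q_i$, then $h^2=2\ell$ and $e|_{Q_i}=-h$.

There are morphisms of smooth projective varieties
\begin{equation}\label{diagram}
Y\longleftarrow\overline Y\longleftarrow Z\stackrel{\pi}{\longrightarrow}W\stackrel{\rho}{\longrightarrow}X .
\end{equation}
Here $Y$ is of K3$^{[3]}$--type and $\overline Y$ is its blow up along disjoint spaces $\P_i\cong\P^3$, $i\in G$. The exceptional divisors $E_i\subset\P^3\times\P^3$ are incidence varieties, with hyperplane classes $h_1,h_2$, the first coming from $\P_i$. The involution $\tau$ is regular on $\overline Y$ and exchanges $h_1$ and $h_2$. Its fixed locus is $\Delta=(Bl_GT)/\pm1$, and $P_i=\Delta\cap E_i$. The variety $Z$ is the blow up of $\overline Y$ along $\Delta$, with exceptional divisor $p:D\to\Delta$. Finally $W=Z/\tau$ is the blow up of $X$ along the $Q_i$. We also regard $D$ as the branch divisor in $W$.

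In $Z$, the divisor $E_i$ becomes $\P(\mathcal U)\times_{Q_i}\P(\mathcal U)$, where $\mathcal U$ is the tautological bundle of the Lagrangian Grassmannian $Q_i$, and $D$ cuts out the diagonal. On this divisor we therefore have
\begin{equation}\label{local}
h_k^2=hh_k-\ell,\qquad E_i=-h_1-h_2,\qquad D=h_1+h_2-h.
\end{equation}
The involution acts on $H^*(Y)$ as a monodromy operator. It negates the classes $\P_i$, agrees with the geometric action on the complement of the $\P_i$, and has invariant Betti numbers $1,7,171,1178$ in degrees $0,2,4,6$ \cite[Section 6]{MRS}.

We let $t$ be the pull back to $Z$ followed by $\rho_*\pi_*$, and $\sigma$ the pull back to $D$ followed by the push forward to $X$.

For $1\le k\le3$ we write a class of $H^{2k}(\Delta,\Q)$ as $z=(\bar z,z_i)$. Here $\bar z\in H^{2k}(T,\Q)$ is induced by $z$ away from $G$, and $z_i$ is the degree of $z$ on $P_i$. A class $w\in H^{2k}(T,\Q)$ is identified with $(w,0)$. A linear subspace of $P_i$ has class $(0,-2\delta_i)$, where $\delta_i$ is the characteristic function of $i$.

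\begin{lem}\label{kummer}
The integral cohomology of $\Delta$ is torsion free and even. The class $(\bar z,z_i)\in H^{2k}(\Delta,\Q)$ is integral if and only if $\bar z$ and the $z_i$ are integral and $i\mapsto z_i\bmod2$ is an element of $\RM_{2k}$ with leading term $\bar z\bmod 2$.
\end{lem}
\begin{proof}
The first assertion is due to Spanier \cite{Sp}. The restriction to $\Delta\setminus\bigcup P_i$ is onto in degree $2k$, and its kernel is spanned by the classes $(0,2\delta_i)$. In degrees at most $6$, the cohomology of this open set is the $\pm1$--equivariant cohomology of $T=(S^1)^8$. Each circle has an equivariant class of degree $1$, with coefficients in the sign representation, which restricts to zero at one fixed point and to the generator at the other. The square free monomials in these eight classes are a basis over the cohomology of the group. Restricting them to $T$ and to the fixed points gives the condition.
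\end{proof}

In particular $(0,2a_i)\in H^{2k}(\Delta,\Z)$ is divisible by $2$ if and only if $a\bmod2\in\RM_{2k-1}$. Hence
\begin{equation}\label{spans}
\text{the linear subspaces of the $P_i$ span a space of dimension }247,\ 163,\ 37\text{ in }H^{2k}(\Delta,\F)
\end{equation}
for $k=1,2,3$. The even Betti numbers of $\Delta$ are $1,284,326,284,1$, and those of $D$ are $1,285,610,610,285,1$.

Let $x_1,\dots,x_4$ be an oriented basis of $H^1(A,\Z)$, and $\xi_1,\dots,\xi_4$ the dual basis of $H^1(A^\vee,\Z)$. Modulo $2$ these are coordinates on $G$, whose points we write as $(x,\xi)$. We call a point \emph{even} or \emph{odd} according to the value of $x\xi=\sum x_k\xi_k$. There are $135$ nonzero even points and $120$ odd points. Through the associated bilinear form, each $\kappa\in G$ is also a character $i\mapsto\kappa(i)=\pm1$.

For $\alpha\in H^2(A)$, let $\alpha'$ be its pull back to $T$ and $\alpha''$ the pull back of its Poincar\'e dual in $H^2(A^\vee)$, so that $(x_1x_2)''=\xi_3\xi_4$. The restriction of $a\in\Lambda_0$ to $T$ is $2\omega_a$, where
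\[
\omega_\alpha=\alpha'+\alpha'',\qquad\omega_f=\textstyle\sum x_k\xi_k .
\]
Indeed, Grothendieck--Riemann--Roch for the two summands of a strictly polystable sheaf gives this up to three signs. Two of them are absorbed by replacing $\alpha$ or $f$ by its opposite. The third is forced because, by Fujiki's relation, $\int_T\omega_a^4$ is proportional to $q(a)^2$.

Let $\Gamma\subset GL(H^1(T,\Z))$ be generated by $SL_4(\Z)$ and by
\begin{equation}\label{nu}
\nu:\quad \xi_1\mapsto\xi_1+x_2,\quad\xi_2\mapsto\xi_2-x_1,\quad x_3\mapsto x_3-\xi_4,\quad x_4\mapsto x_4+\xi_3 ,
\end{equation}
the other basis vectors being fixed. This is the Chevalley group $\mathrm{Spin}_7(\Z)$ in its spin representation. It is perfect, it preserves $\omega(\Lambda_0)$ and so acts on $\Lambda_0$, and it acts on $G$ through the spin representation of $Sp_6(\F)$. The subgroup $SL_4(\F)$ has four orbits on $G\setminus0$: the nonzero points of $A[2]$, those of $A^\vee[2]$, the other $105$ even points, and the odd points. Moreover $H^1(SL_4(\F),G)=0$ \cite{Be}.

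We use two results on monodromy.
\begin{enumerate}
\item[(a)] Every element of $O^+(\Lambda)$ is induced by a monodromy operator of $X$, and every element of $O^+(\Lambda_0)$ by a loop of locally trivial deformations of $K$ \cite{MR}.
\item[(b)] The group of automorphisms of $X$ acting trivially on $\Lambda$ is $G$ \cite{MW}. By the Torelli theorem, in the form of \cite{Ma3}, every monodromy operator acting trivially on $\Lambda$ comes from $G$.
\end{enumerate}
Let $\varphi\in\Gamma$ and choose a loop as in (a). Diagram \eqref{diagram} deforms along it, and $Y$ comes back up to flops of the $\P_i$ (see \cite[Section 5]{MRS} and \cite[Section 4]{FF1}). We get compatible operators on the cohomology of $X$, $Y$ and $\Delta$. After composing with an element of $G$, they fix $Q_0$. The induced automorphism of $H^1(T)$, defined up to sign, acts on the forms $\omega_a$ as $\varphi$ does. It equals $\pm\varphi$, because the quotients $\omega_a^{-1}\omega_b$ generate the even Clifford algebra, which is the full matrix algebra. By (b) we obtain an action of $\Gamma$ on $H^*(X,\Z)$, with $\varphi(Q_i)=Q_{\varphi(i)}$.

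\section{The cohomology of $Y$}\label{lattice}

Put $L=H^2(Y,\Z)$. The eigenspace decomposition for $\tau$ is $L_\Q=\Lambda_{0,\Q}\oplus B$, with $\dim B=16$. Comparing Fujiki constants gives $q_Y=2q$ on $\Lambda_0$. We denote by a dot the Euclidean product $-q_Y$ on $B$. Let $\lambda_i\in L^*\cap B$ be the class of a line in $\P_i$.

\begin{prop}\label{H2}
\begin{enumerate}
\item The space $B$ has an orthogonal basis $(r_x)_{x\in\F^4}$ of vectors of square $2$ with the following property. Set $\hat r_\xi=\frac14\sum_x(-1)^{x\xi}r_x$ and, for $i=(x,\xi)$, set $r_i=r_x$ and $r_i'=(-1)^{x\xi}\hat r_\xi$. Then $\lambda_i=\pm(r_i-r_i')$, and the two lifts of $i$ to $Y$ act by $r_y\mapsto\pm(-1)^{y\xi}r_{x+y}$.
\item For $a\in\Lambda_{0,\Q}$ and $\beta\in B$, the class $\frac12a+\beta$ lies in $L$ if and only if $a\in\Lambda_0$, the numbers $\beta\cdot\lambda_i$ are integers, and their parity is an element of $\RM_2$ with leading term $\omega_a$. Every $\beta$ such that all $\beta\cdot\lambda_i$ are integers occurs.
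\item The class $d=\frac14f+r_0$ generates $L^*/L\cong\Z/4$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By \cite[Theorem 1.1]{HHT} we have $\lambda_i\cdot\lambda_i=3$ and $[\P_i]=\frac16\lambda_i^3+\frac1{24}\lambda_ic_2(Y)$. The class $c_2(Y)$ has degree $-4$ on $\P_j$, so $\int[\P_i][\P_j]=(m^3-m)/6$ with $m=-\lambda_i\cdot\lambda_j$. Hence $\lambda_i\cdot\lambda_j\in\{0,\pm1\}$ for $i\ne j$. The group $\wt G$ of order $512$ formed by the lifts of $G$ thus permutes the vectors $\pm\lambda_i$ simply transitively. Let $B'$ be their span. Since $\dim B'\le16$, Cauchy--Schwarz applied to the eigenvalues of the Gram matrix gives $\sum_j(\lambda_0\cdot\lambda_j)^2\ge 256\cdot9/16=144$. So at least $135$ indices $j\neq0$ have $\lambda_0\cdot\lambda_j\ne0$, and these generate $G$.

Composing with $\tau$, we make the operators attached to elements of $\Gamma$ fix $\lambda_0$. Such an operator which is trivial on $G$ fixes the above $\lambda_j$. It therefore centralizes $\wt G$ and is trivial on $B'$. Thus $SL_4(\F)$ acts on $B'$ and on $\wt G$.

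Squaring in $\wt G$ is an invariant quadratic form on $G$, so it is $0$ or $x\xi$. Suppose that it is $0$, so that $\wt G$ is abelian. The characters occurring in $B'$ form an invariant set of at most $16$ points, spanning the affine space of characters that are nontrivial on $\tau$. This affine space has a fixed point, as $H^1(SL_4(\F),G)=0$. An invariant spanning set then has at least $30$ points, a contradiction.

So $\wt G$ is extraspecial, and $B_{\mathbb R}=B'_{\mathbb R}$ is its faithful irreducible representation, which has the form in the statement. By the vanishing of $H^1$ again, we can choose the basis so that $SL_4(\F)$ permutes it in the natural way. Then $\lambda_0=ur_0+u'\hat r_0$, with $2u^2+2u'^2+uu'=3$. Lifts of odd points are antisymmetric, so $\lambda_0\cdot\lambda_j=0$ for odd $j$. Hence $\lambda_0\cdot\lambda_j=\pm1$ for all even $j\ne0$. On the orbit of length $105$ this says $uu'=\pm1$. It follows that $u=-u'=\pm1$. The $r_x$ are rational combinations of the $\lambda_i$, so they lie in $B$.

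(2) Let $O$ be the lattice spanned by the $\lambda_i$. A vector $\beta$ is in $O^*$ if and only if the numbers $\beta\cdot r_x$ and $\beta\cdot\hat r_\xi$ are all in $\Z$ or all in $\frac12+\Z$. The second case occurs for $\lambda_0$. The first case means that $x\mapsto\beta\cdot r_x$ is an integral function whose sum is even on each affine hyperplane and divisible by $4$ on $\F^4$. These functions form a subgroup of index $2^6$ of $\Z^{16}$, and
\begin{equation}\label{quadrics}
\text{their reductions modulo $2$ are all the polynomials of degree at most $2$ in $x$.}
\end{equation}
The same holds with $\hat r_\xi$ in place of $r_x$. Hence $O^*$ has discriminant $2^{-16}\cdot2^{12}/4=2^{-6}$.

The restriction of $\frac12a+\beta$ to $\Delta$ is $(\omega_a,-\beta\cdot\lambda_i)$. By Lemma \ref{kummer}, $L$ is contained in the lattice $L'$ defined by the stated conditions. Now $L'\cap\Lambda_{0,\Q}=\Lambda_0$ has discriminant $2^8$ for $q_Y$. So $L'$ has discriminant at least $4$, with equality only if it projects onto $O^*$. Since $L$ has discriminant $4$, both assertions follow.

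(3) The parity of $\beta\cdot\lambda_i$ contains the term $x\xi$ exactly in the half integral case. By (2) this gives $\beta\cdot r_0\equiv\frac14(a,f)\bmod\Z$, that is, $d\in L^*$. Also by (2), $2d\notin L$.
\end{proof}

We identify $\Sym^2B$ with the symmetric operators on $B$, and write $\one$ for the identity. For even $\kappa\ne0$, let $g_\kappa\in\wt G$ be the lift such that $g_\kappa\lambda_0\cdot\lambda_0=1$. Then $\one$ and the $g_\kappa$ form an orthogonal basis of $\Sym^2B$, and
\begin{equation}\label{gk}
g_\kappa\lambda_i\cdot\lambda_i=\kappa(i),\qquad \textstyle\sum_\kappa g_\kappa=16\,\lambda_0\otimes\lambda_0-3\cdot\one .
\end{equation}
The action of $\varphi\in\Gamma$ on $B$ is determined by $\varphi\lambda_0=\lambda_0$ and $\varphi g_\kappa\varphi^{-1}=g_{\varphi(\kappa)}$.

The spin embedding identifies the nonzero even points of $G$ with the Lagrangian subspaces of $\F^6$. The group $Sp_6(\F)$ has two orbits on the $1575$ triples of such points with sum zero (see \cite[Section 9.4]{BCN} for this geometry). One consists of the $315$ triples of Lagrangians through a plane, which we call \emph{lines}. The other has length $1260$.

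\begin{lem}\label{lines}
If $\kappa_1+\kappa_2+\kappa_3=0$, then $g_{\kappa_1}g_{\kappa_2}g_{\kappa_3}$ equals $-\one$ for a line and $\one$ otherwise.
\end{lem}
\begin{proof}
The product is $\pm\one$, and the sign is constant on each orbit. By \eqref{gk}, $\tr(\sum g_\kappa)^3=45^3-15\cdot3^3=6\cdot16\cdot945$. So the sum of the signs is $945=1260-315$.
\end{proof}

The next lemma collects what we need about manifolds of K3$^{[3]}$--type. We write $\langle\ ,\ \rangle$ for the bilinear form of $q_Y$.

\begin{lem}\label{theta}
The ring $H^*(Y,\Z)$ is torsion free. There is a linear injection $\theta:L_\Q\to H^4(Y,\Q)$, commuting with the monodromy operators that fix $d$ modulo $L$, such that:
\begin{enumerate}
\item $H^4(Y,\Q)=\Sym^2L_\Q\oplus\theta(L_\Q)$ and $H^6(Y,\Q)=L\cdot H^4(Y,\Q)$;
\item $c(y):=\frac12y^2+dy+\theta(y)$ is integral for all $y\in L$;
\item $H^4(Y,\Z)/\Sym^2L$ has no $2$--torsion, and modulo torsion it is $\theta(L^*)$;
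\item $\theta(L)$ is orthogonal to $\Sym^4L$, and
\[
\int y_1\theta(y_2)y_3\theta(y_4)=-\tfrac14\big(\langle y_1,y_3\rangle\langle y_2,y_4\rangle-\langle y_1,y_2\rangle\langle y_3,y_4\rangle-\langle y_1,y_4\rangle\langle y_2,y_3\rangle\big).
\]
\end{enumerate}
\end{lem}
\begin{proof}
We may take $Y=S^{[3]}$ and $d=\delta/4$, where $2\delta$ is the exceptional divisor. The universal sheaf attaches a $K$--theory class to each element of the Mukai lattice of $S$. By \cite{Ma1}, the cohomology is torsion free and generated by the Chern classes of these. For $y\in L$ the class has rank $0$ and first Chern class $y$. We call its second Chern class $c(y)$ and define $\theta$ by (2).

Up to sign, $\theta(y)$ is a component of the Chern character of the universal class normalized by $\exp(\delta/4)$. This gives linearity, and equivariance by \cite{Ma2}. It also shows that the $\theta$--components of the second Chern classes fill the projection $L^*$ of the Mukai lattice. The torsion of $H^4/\Sym^2L$ is $\Z/3$ by \cite{Ka}, whence (3).

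The LLV decomposition of $H^*(Y)$ is $V_{(3)}\oplus\wedge^2V$, where $V$ is the standard representation \cite{GKLR}. This gives (4) up to a constant, and it gives (1) once the constant is nonzero. Take orthogonal classes $y,a\in H^2(S)$, and let $N$ be the class of subschemes having a double point on $y$. Then $\theta(y)=\frac12N-\frac14\delta y$. The integrals of $N^2a^2$, $N\delta ya^2$, $\delta^2y^2a^2$ are $-2,-2,-4$ times $q_Y(y)q_Y(a)$. So the constant is $-\frac12+\frac12-\frac14=-\frac14$.
\end{proof}

The groups $\wt G$ and $\Gamma$ fix $d$ modulo $L$, so they commute with $\theta$. For $b,b'\in B$ we put $b\wedge b'=\frac12(b\theta(b')-b'\theta(b))$. Then
\begin{equation}\label{invariants}
H^4(Y,\Q)^\tau=\Sym^2\Lambda_{0,\Q}\oplus\theta(\Lambda_{0,\Q})\oplus\Sym^2B,\qquad H^6(Y,\Q)^\tau=\Lambda_0\cdot H^4(Y,\Q)^\tau\oplus\wedge^2B .
\end{equation}

\begin{rem}
By \cite{Ma2}, an isometry $L\cong H^2(S^{[3]},\Z)$ matching $d$ and $\delta/4$ in the discriminant groups is, up to sign, a parallel transport. It extends uniquely to a ring isomorphism commuting with $\theta$. So Proposition \ref{H2}, with \cite{LS} and \cite{QW}, describes $H^*(Y,\Z)$ in our coordinates.
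\end{rem}

\section{The rational cohomology ring}\label{ring}

For $y\in H^4(Y,\Q)^\tau$ we put $\wt y=\frac12t(y)$, and we let $y_i$ be the degree of $y$ on $\P_i$.

\begin{lem}\label{correction}
\begin{enumerate}
\item $\pi^*\rho^*\wt y=y+\sum_iy_iE_i(h_1-\frac12D)$, and $\wt y|_{Q_i}=-y_i\ell$.
\item $2\int_X\wt y^{\,3}=\int_Yy^3+\frac12\sum_iy_i^3$.
\item $t(\P_i)=-2Q_i$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By \eqref{local}, $(h_1+h_2)(h_1-\frac12D)=hh_1$. So the right hand side restricts on $E_i$ to $y_i(h_1^2-hh_1)=-y_i\ell$. The two sides agree away from the $E_i$, and both restrict on $E_i$ to a multiple of $\ell$. Their difference is $\sum E_ic_i$, where $c_i\in H^2(E_i)$ and $(h_1+h_2)c_i\in\Q\ell$. This forces $c_i=0$.

(2) By (1), the contribution of $E_i$ is $y_i^3\int_{E_i}(h_1-\frac12D)(h_1^4-h_1^2\ell+\ell^2)=\frac12y_i^3$.

(3) Let $z\in H^6(Y)$ have degree $m$ on $\P_i$. On the exceptional divisor over $Q_i$, whose relative hyperplane class is $h_1+h_2$, the class $\pi_*z$ restricts to $m(h_1^3+h_2^3)=m(\ell(h_1+h_2)-2h\ell)$. By the blow up formula, $t(z)$ has degree $-2m$ on $Q_i$. The class $t(\P_i)$ is a multiple of $Q_i$, and $\P_i^2=Q_i^2$, so the claim follows.
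\end{proof}

The map $\rho_*\pi_*$ is rationally onto. Counting dimensions, we get
\begin{equation}\label{decomposition}
\begin{aligned}
H^4(X,\Q)&=t(H^4(Y,\Q)^\tau)\oplus\sigma(H^2(T,\Q)),\\
H^6(X,\Q)&=t(H^6(Y,\Q)^\tau)\oplus\sigma(H^4(T,\Q))\oplus\textstyle\bigoplus_i\Q Q_i .
\end{aligned}
\end{equation}
The second sum is orthogonal, and on its first two summands
\begin{equation}\label{pairings}
\int_Xt(y)t(y')=2\int_Yyy',\qquad\int_X\sigma(w)\sigma(w')=-\int_Tww' .
\end{equation}
Indeed, these classes vanish on the $E_i$, and $D\subset W$ has degree $-2$ on the fibers of $p$. For $a\in\Lambda_0$, the projection formula gives
\begin{equation}\label{projection}
t(1)=2,\qquad t(ay)=a\,t(y),\qquad\sigma(1)=2e,\qquad\sigma(\omega_aw)=\tfrac12a\,\sigma(w).
\end{equation}

\begin{proof}[Proof of Theorem \ref{rational}]
Let $V=\Q\epsilon_0\oplus\Lambda_\Q\oplus\Q\epsilon_1$, where $\epsilon_0,\epsilon_1$ are isotropic and $(\epsilon_0,\epsilon_1)=-1$. By \cite[Theorem 3.39]{GKLR}, as a module over the LLV algebra $\mathfrak{so}(V)$,
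\[
H^*(X,\Q)=V_{(3)}\oplus\wedge^3V\oplus V^{\oplus135}\oplus\Q^{240}.
\]
Here $V_{(3)}$ is the subring generated by $\Lambda$, and $a\in\Lambda$ acts on $V$ by $\epsilon_0\mapsto a$, $b\mapsto(a,b)\epsilon_1$. The subalgebra $\mathfrak{so}(\Lambda_\Q)$ acts by derivations, and its real span contains the Weil operator. This gives the decompositions of Hodge structures in the statement. The integrals are topological, so we compute them on O'Grady's resolution.

Put $\gamma_\kappa=\frac18t(g_\kappa)$. By \eqref{invariants} and \eqref{decomposition}, it spans the $\kappa$--eigenspace of $G$ in $H^4(X,\Q)$. Since $G$ commutes with $\mathfrak{so}(V)$, the $\gamma_\kappa$ generate the $135$ copies of $V$, and $G$ is trivial on $V_{(3)}\oplus\wedge^3V$. For odd $\kappa$, the $\kappa$--eigenspace of $H^6(X,\Q)$ contains
\[
p_\kappa=\tfrac1{32}\textstyle\sum_i\kappa(i)Q_i
\]
and $\frac12t(g)$, where $g\in\wedge^2B$ is a lift of $\kappa$. By \eqref{pairings} and Lemma \ref{theta}(4), these two classes are orthogonal of square $-1$. They are the $240$ classes $p_j$, and we denote their span by $P$.

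The class $\psi\in\wedge^2\Lambda$ corresponds to $\epsilon_0\wedge\psi\in\wedge^3V$, and $a\psi$ to $a\wedge\psi+\epsilon_0\wedge\epsilon_1\wedge\iota_a\psi$. The invariant form on $\wedge^3V$ is unique up to a scalar, so
\[
\int a^2\psi^2=k\big(q(a)q(\psi)-2q(\iota_a\psi)\big)
\]
for some $k\ne0$. By Schur's lemma, a monodromy operator acts on $\wedge^2\Lambda$ naturally up to a sign. For $\Gamma$, which is perfect, there is no sign. Thus $H^4(X,\Q)$ contains the $\Gamma$--module $\Lambda_{0,\Q}$ twice, as $e\Lambda_{0,\Q}$ and as $e\wedge\Lambda_{0,\Q}$. The space $t\theta(\Lambda_{0,\Q})$ is orthogonal to $ea^3=4\sigma(\omega_a^3)$ for $a\in\Lambda_0$, so it is the second copy. We scale the embedding of $\wedge^2\Lambda_\Q$ so that
\[
t(\theta(a))=e\wedge a .
\]
For orthogonal $a,b\in\Lambda_0$, Lemma \ref{theta}(4) and \eqref{pairings} give $\int b^2(e\wedge a)^2=-2q(a)q(b)$. Hence $k=1$.

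Fujiki's relation on $Y$ gives $\int_Ya^2g_\kappa^2=2\tr(g_\kappa^2)q_Y(a)=64q(a)$. So $\int a^2\gamma_\kappa^2=2q(a)$ for $a\in\Lambda_0$, and by invariance for all $a$. If $\kappa_1+\kappa_2+\kappa_3=0$, then Fujiki's relation, \eqref{gk} and Lemma \ref{correction}(2) give
\[
2\cdot4^3\int\gamma_{\kappa_1}\gamma_{\kappa_2}\gamma_{\kappa_3}=-8\tr(g_{\kappa_1}g_{\kappa_2}g_{\kappa_3})+128 .
\]
By Lemma \ref{lines}, the integral is $2$ for a line and $0$ otherwise. The remaining monomials which are $G$--invariant are $a^4\psi$, $\psi^3$ and $\psi\gamma_\kappa^2$. They integrate to zero, as $\mathfrak{so}_8$ has no invariants of these types. By hard Lefschetz the ring is generated in degrees at most $6$, and Poincar\'e duality gives the presentation.
\end{proof}

Let $q^\vee\in\Sym^2\Lambda_\Q$ be the dual of $q$.

\begin{prop}\label{formulas}
In degrees at most $6$, the maps $t$ and $\sigma$ are determined by \eqref{projection}, by the definition of the $p_j$, and by the following rules.
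\begin{enumerate}
\item The map $t$ kills the antiinvariant classes of degree at most $4$, and those of degree $6$ orthogonal to all $\P_i$. Moreover
\[
t(\theta(a))=e\wedge a,\qquad t(g_\kappa)=8\gamma_\kappa,\qquad t(\one)=-4e^2-2q^\vee,\qquad t(\P_i)=-2Q_i,
\]
\begin{equation}\label{Q}
Q_i=\frac1{192}\,e(2e^2+q^\vee)-\frac1{16}\sum_{\kappa\ne0\text{ even}}\kappa(i)\,e\gamma_\kappa+\frac18\sum_{\kappa\text{ odd}}\kappa(i)\,p_\kappa .
\end{equation}
\item The map $\sigma$ is $\Gamma$--equivariant. It kills $P_i$ and sends a plane of $P_i$ to $Q_i$. For $\alpha\in H^2(A)$,
\begin{equation}\label{sigma}
\sigma(\alpha')=\tfrac12e\alpha+f\wedge\alpha,\qquad\sigma(\alpha'')=\tfrac12e\alpha-f\wedge\alpha .
\end{equation}
\end{enumerate}
The group $\Gamma$ fixes $e$, permutes the $\gamma_\kappa$ and the $p_\kappa$, and acts naturally on $\wedge^2\Lambda$ and on $t(\wedge^2B)$.
\end{prop}
\begin{proof}
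By invariance, $\wt\one=me^2+m'q^\vee$. Restriction to $Q_i$ gives $2m-m'=-3$. Integration against $a^4$, for $a\in\Lambda_0$, gives $-24m+144m'=-96$. So $m=-2$ and $m'=-1$.

On $Q_i$, the classes $a\in\Lambda$ and $\gamma_\kappa$ restrict to $\frac12(a,e)h$ and $-\frac14\kappa(i)\ell$. The space $\wedge^2\Lambda$ restricts to zero, having no $\Gamma$--invariant linear form. By Theorem \ref{rational}, the two sides of \eqref{Q} have the same pairing with every class.

In (2), $p^{-1}(P_i)=\P(\mathcal U)$ is contracted onto $Q_i$, and the preimage of a plane maps birationally onto $Q_i$. The $\Gamma$--module $H^2(T,\Q)$ is the sum of $\omega(\Lambda_{0,\Q})$ and of a copy of $\wedge^2\Lambda_{0,\Q}$ containing the classes $\alpha'-\alpha''$. Also $H^4(T,\Q)=\omega(\Lambda_0)\cdot H^2(T,\Q)$. So \eqref{sigma} determines $\sigma$. We have $\sigma(\omega_\alpha)=e\alpha$, and $\sigma(\alpha'-\alpha'')$ is a multiple of $f\wedge\alpha$ by equivariance. Take orthogonal $\alpha,a\in H^2(A)$ of square $2$. Then $\int a^2\sigma(\alpha'-\alpha'')^2=-32$ by \eqref{pairings}, while $\int a^2(f\wedge\alpha)^2=-8$. This proves \eqref{sigma} up to exchanging $\alpha'$ and $\alpha''$. That ambiguity is removed in Step 4 of the proof of Proposition \ref{swap}, and plays no role before then.
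\end{proof}

The signs of the $\lambda_i$ depend on the choice of the birational model $Y$. Changing them modifies $t(y)$, for integral $y$, by integral multiples of the $Q_i$. So they do not affect the lattices in Theorem \ref{integral}.

\section{The integral cohomology}\label{smith}

In this section coefficients are integral unless otherwise stated.

\begin{lem}\label{tate}
$H^1(\tau,H^{2k}(Z))=0$ for $k\le2$.
\end{lem}
\begin{proof}
Blowing up $\Delta$ adds trivial modules, so we may work on $\overline Y$. By Proposition \ref{H2}(2), the parity of $b\cdot\lambda_i$, for $b\in L\cap B$, embeds $H^1(\tau,L)$ in $\RM_1$. The vectors $r_0+r_x$ and $\hat r_0+\hat r_\xi$ show that it is onto. On $\overline Y$ we have $b+\tau b=\sum(b\cdot\lambda_i)E_i$. So this embedding is the connecting map of
\[
0\to\textstyle\bigoplus\Z E_i\to H^2(\overline Y)\to L\to0 ,
\]
which settles $k=1$. It also shows that $L\cong\Z[\tau]^7\oplus\Z_-^9$, where $\Z_-$ is the sign module.

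The module $H^4(\overline Y)$ is an extension of $H^4(Y)$ by the free $\Z[\tau]$--module $\bigoplus H^2(E_i)$. Moreover $\Sym^2L$ is a permutation module. By Lemma \ref{theta}(3), it suffices to show that the connecting map
\[
\partial:H^1(\tau,L^*)\to\widehat H^0(\tau,\Sym^2L)
\]
is injective. The target contains $\Sym^2H^1(\tau,L)=\Sym^2\RM_1$. Since $(1-\tau)d=2r_0$ has parity $1$, the source contains $\RM_1/\RM_0$ with index $2$, and the other coset is that of $\lambda_0$. The group $G$ acts trivially on $\RM_1/\RM_0$ and without fixed points on the other coset.

As $G$ is a $2$--group, a nonzero kernel would contain a nonzero invariant element. This would be the class of some $b\in L\cap B$ of nonconstant parity. But then $\partial b=(1+\tau)c(b)=b(b+2r_0)$ is a product of two nonzero elements of $\RM_1$, hence nonzero in $\Sym^2\RM_1$.
\end{proof}

Let $d_k$ be the dimension of the $\F$--vector space $H^{2k}(W)/\pi_*H^{2k}(Z)$. Let $J_k$ be the image of $H^{2k}(W,\F)\to H^{2k}(D,\F)$, and put $m_k=\dim J_k$. Notice that a class $\pi_*y$ restricts to $2y|_D$.

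\begin{lem}\label{sequences}
\begin{enumerate}
\item If $H^1(\tau,H^{2j}(Z))=0$ for all $j\le k$, then $H^{2k+1}(W)=0$.
\item If $H^{2k+2}(W)$ is torsion free, then $d_k=b_{2k}(D)-m_{5-k}$.
\item $\dim\widehat H^0(\tau,H^{2k}(Z))\le d_k+d_{6-k}$, with equality if $H^*(W)$ is torsion free.
\end{enumerate}
\end{lem}
\begin{proof}
The cohomology of $Z$ and of $D$ is torsion free and even.

(1) Since $\tau$ acts freely outside $D$, there is a long exact sequence
\[
H^n(W)\to H^n_\tau(Z)\to H^n_\tau(D)/H^n(D)\to H^{n+1}(W).
\]
Let $u$ generate $H^2(\tau,\Z)$ and let $\zeta$ be the class of the normal bundle of $D$ in $Z$. The Gysin image of $z\in H^*_\tau(D)$ restricts to $(u+\zeta)z$, so the middle arrow is always onto. Thus $H^{2k+1}(W)$ injects into $H^{2k+1}_\tau(Z)$, which vanishes by the Borel spectral sequence.

(2) Consider the exact sequence of sheaves $0\to\F\to\pi_*\F\to j_!\F\to0$, where $j$ is the inclusion of $W\setminus D$. It identifies the kernel of $\pi^*$ on $H^{12-2k}(W,\F)$ with $H^{11-2k}(W,D;\F)$. By duality, the cokernel of $\pi_*$ on $H^{2k}(W,\F)$ has dimension
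\[
b_{2k}(D)-m_{5-k}+\dim H^{2k+1}(W,\F).
\]
Under our assumption, universal coefficients show that this dimension is also $d_k+\dim H^{2k+1}(W,\F)$.

(3) We have $(1+\tau)H^{2k}(Z)\subset\pi^*H^{2k}(W)\subset H^{2k}(Z)^\tau$. The first index is that of $\pi_*H^{2k}(Z)$ in $H^{2k}(W)$ modulo torsion. By duality, the second is the analogous index in degree $12-2k$.
\end{proof}

By the two lemmas, $H^3(W)=H^5(W)=0$. So $H^{10}(W)$ and $H^8(W)$ are torsion free, and
\begin{equation}\label{dm}
d_4=285-m_1,\qquad d_3=610-m_2 .
\end{equation}
Let $\Omega_i\subset W$ be the exceptional divisor over $Q_i$. The classes $\Omega_i$, $\Omega_ih$, $\Omega_i\ell$, $\Omega_ih\ell$ are killed by $\rho_*$. The first restricts on $D$ to $P_i$. The restrictions of the other three are sent by $p_*$ to $P_i$, to a plane of $P_i$ and to a line of $P_i$.

\begin{prop}\label{H4}
Let $y\in H^4(Y,\Q)^\tau$ and $w\in H^2(T,\Q)$. The class $x=\wt y+\frac12\sigma(w)$ is integral if and only if $y$ and $z=(w,y_i)\in H^2(\Delta,\Q)$ are integral. In this case $\rho^*x|_D\equiv y|_\Delta+\zeta z$ modulo $2$.
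\end{prop}
\begin{proof}
By \eqref{spans}, the classes $\Omega_i$ and $\rho^*e$ give $m_1\ge248$, so $d_4\le37$. By \eqref{spans} again, the classes $\Omega_ih\ell$ span at least $37$ dimensions modulo $\pi_*H^8(Z)$. Hence $d_4=37$ and $H^8(X)=\rho_*\pi_*H^8(Z)$.

By duality, $x$ is integral if and only if $\pi^*\rho^*x$ is. Lemma \ref{correction}(1) gives
\[
\pi^*\rho^*x=y+\textstyle\sum_iy_iE_ih_1+Dz ,
\]
and the blow up formula yields the criterion. The middle term restricts on $D$ to $(0,-2y_i)\in H^4(\Delta)$. This is divisible by $2$, because the parity of $y_i$ lies in $\RM_2$.
\end{proof}

Let $C\subset\RM_4$ be the space of functions whose leading term has zero exterior product with $\omega_\alpha\omega_f$ for all $\alpha\in H^2(A)$. These are six independent conditions, so $\dim C=157$. Put
\[
M_0=t(H^6(Y))+\sigma(H^4(\Delta))=\rho_*\pi_*H^6(Z).
\]

\begin{prop}\label{code}
The ring $H^*(X)$ is torsion free. The map sending $x\in H^6(X)$ to the function $i\mapsto\int_{Q_i}x\bmod2$ induces an isomorphism $H^6(X)/M_0\cong C$.
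\end{prop}
\begin{proof}
We first show that $m_2\ge290$. Apply Proposition \ref{H4} to the products $y=bb'$ with $b,b'\in L\cap B$, whose parities span $\RM_2$. Together with the classes $\Omega_ih$, they show that $p_*:J_2\to H^2(\Delta,\F)$ is onto. The target has dimension $284$. We exhibit six independent elements of the kernel.

Let $v_1,\dots,v_4$ be the standard basis of $\F^4$. Let $\phi$ and $\phi'$ be the characteristic functions of $\{x_3=x_4=0\}$ and $\{\xi_1=\xi_2=0\}$ in $G$. Put
\begin{equation}\label{example}
\alpha=x_3x_4\in H^2(A),\qquad\beta=\tfrac12\sum_{x_3=x_4=0}r_x,\qquad y_0=\tfrac12\alpha+\beta .
\end{equation}
Then $y_0\in L$ and $(\beta\cdot\lambda_i)^2=\phi+\phi'-2\phi\phi'$. So $y_0\tau(y_0)$ restricts on $\Delta$ to $(2x_3x_4\xi_1\xi_2,\,2\phi\phi'-\phi-\phi')$. By Lemma \ref{kummer}, this is congruent to $(0,-\phi-\phi')$ modulo $2H^4(\Delta)$.

Next, for $v\ne0$ we have
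\[
(r_0+r_v)\cdot(r_i-r_i')=2[x\in\{0,v\}]-(-1)^{x\xi}[v\xi=0],
\]
where brackets denote characteristic functions. Hence the cup product $(r_0+r_{v_1})(r_0+r_{v_2})$ restricts to $(0,\phi'+2\chi')$, where $\chi'\bmod2$ is a quartic with leading term $x_3x_4\omega_f$. Symmetrically, $(\hat r_0+\hat r_{v_3})(\hat r_0+\hat r_{v_4})$ restricts to $(0,\phi+2\chi)$, where $\chi\bmod2$ has leading term $\xi_1\xi_2\omega_f$.

The sum $y$ of these three classes has even degrees $y_i$, so $\wt y$ is integral. The corresponding term $\zeta z$ is cancelled modulo $2$ by classes $\Omega_ih$, since $\zeta\equiv h$ over $P_i$ by \eqref{local}. Thus $J_2$ contains $(0,2\chi+2\chi')$, and $\chi+\chi'$ has leading term $\omega_\alpha\omega_f$. Permuting the indices gives six independent classes.

By \eqref{dm} we get $d_3\le320$. The traces of $\tau$ on $H^0(Z)$, $H^2(Z)$, $H^4(Z)$ are $1$, $-9+257=248$, $43+284=327$. As $\chi_{top}(D)=1792$, the trace on $H^6(Z)$ is $640$. The trace of an involution on a lattice equals $\dim\widehat H^0-\dim H^1$. So Lemma \ref{sequences}(3) gives
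\[
640+\dim H^1(\tau,H^6(Z))\le2d_3\le640 .
\]
Therefore $d_3=320$, $m_2=290$ and $H^1(\tau,H^6(Z))=0$. By Lemma \ref{tate} and duality, $H^1(\tau,H^*(Z))=0$. By Lemma \ref{sequences}(1), the odd cohomology of $W$ vanishes. Hence $H^*(W)$ and $H^*(X)$ are torsion free.

Now $d_2=327-37=290$, so $m_3=320$ by Lemma \ref{sequences}(2). The spaces $J_2$ and $J_3$ are orthogonal, because the branch divisor $D$ is divisible by $2$ on $W$. As $290+320=610$, each is the annihilator of the other. It follows that $p_*J_3$ is the annihilator in $H^4(\Delta,\F)$ of our six classes. So the degrees of its elements on the $P_i$ form exactly the space $C$.

For $x\in H^6(X)$, the degree of $p_*(\rho^*x|_D)$ on $P_i$ is $\int_{Q_i}x$. Classes in $\ker\rho_*$ give even degrees, and so do the classes of $M_0$. Hence $H^6(X)/M_0$ maps onto $C$. Finally, the classes $\Omega_i\ell$ and \eqref{spans} show that its dimension is at most $320-163=157$.
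\end{proof}

\section{The middle cohomology}\label{middle}

It remains to find integral classes with prescribed parity on the quadrics. We obtain them from a monodromy operator that does not preserve the covering.

\begin{prop}\label{swap}
There is a monodromy involution $s$ of $H^*(X,\Z)$ which exchanges $e$ and $f$, fixes $H^2(A)$, acts naturally on $\wedge^2\Lambda$, and satisfies
\[
s\gamma_\kappa=\begin{cases}-\gamma_\kappa&\kappa\in A[2]\cup A^\vee[2],\\ \ \ \gamma_\kappa&\text{otherwise,}\end{cases}\qquad\quad
sp_\kappa=\frac1{32}\sum_i\kappa(i)\,t(r_i'\wedge r_i).
\]
\end{prop}
\begin{proof}
\emph{Step 1: the choice of $s$.} By (a) in Section \ref{covering}, the reflection in $e-f$ is induced by a monodromy operator $s$. By (b), it normalizes $G$ and commutes with $SL_4(\Z)$ modulo $G$. The $SL_4(\F)$--module $G$ has no nontrivial automorphism, so $s$ centralizes $G$. Hence $s\gamma_\kappa=\pm\gamma_\kappa$. An element of $G$ is determined by its action on the $\gamma_\kappa$. So $s^2=1$, and the commutators of $s$ with $SL_4(\Z)$ define a cocycle of $SL_4(\F)$ with values in $G$. This is a coboundary. After changing $s$ by an element of $G$, it commutes with $SL_4(\Z)$.

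\emph{Step 2: the classes $\gamma_\kappa$.} Let $\varepsilon_1,\varepsilon_2,\varepsilon_3$ be the signs by which $s$ acts on the orbits of lengths $15,15,105$. Each point is on $7$ lines, so at most $210$ lines meet the first two orbits. Some line therefore lies in the third orbit, and $\varepsilon_3=1$ by Theorem \ref{rational}.

Let $g$ be the sum of the $g_\kappa$ weighted by these signs. For $b,b'\in B$ we have
\[
16\,bb'=(b\cdot b')\one+\textstyle\sum_\kappa(g_\kappa b\cdot b')g_\kappa .
\]
The class $s\wt\one=-2f^2-q^\vee$ restricts to $\ell$ on $Q_0$. So $s\wt{bb'}$ restricts to $\frac1{16}\big((\one-g)b\cdot b'\big)\ell$. The classes $s\sigma(w)$, $w\in H^2(T)$, lie in $f\cdot f^\perp\oplus\wedge^2\Lambda_\Q$ and restrict to zero. By Proposition \ref{H4}, the form $\frac1{16}(\one-g)$ is thus integral on $L\cap B$.

The sums of the $g_\kappa$ over the first two orbits are $8\,\hat r_0\otimes\hat r_0-\one$ and $8\,r_0\otimes r_0-\one$. With \eqref{gk}, this shows that $\one-g$ acts as $2+\varepsilon_1+\varepsilon_2$ on the orthogonal complement of $r_0$ and $\hat r_0$. That complement contains $r_{v_1}-r_{v_2}$ and $r_{v_1}-r_{v_3}$, which lie in $L$ and have product $2$. Hence $\varepsilon_1=\varepsilon_2=-1$, and $\one-g=16(r_0\otimes\hat r_0+\hat r_0\otimes r_0)$. Translating by $G$, we get
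\begin{equation}\label{restriction}
s\wt{\beta^2}\big|_{Q_i}=2(\beta\cdot r_i)(\beta\cdot r'_i)\,\ell\qquad\text{for }\beta\in B.
\end{equation}

\emph{Step 3: the space $\wedge^2\Lambda$.} Here $s$ is $\varepsilon=\pm1$ times the natural action. Write $x_1\xi_1=\frac14\omega_f+w$. The class $w$ lies in the adjoint representation of $SL_4$, so $\sigma(w)\in\wedge^2H^2(A,\Q)$. By Proposition \ref{H4}, some $y\in\Sym^2B$ makes $\wt y+\frac12\sigma(x_1\xi_1)$ integral. The class $s\wt y$ lies in the first summand of \eqref{decomposition}, and $\sigma(\omega_f)=ef$ is fixed by $s$. Applying $s$ and Proposition \ref{H4}, we find that $\frac14\omega_f+\varepsilon w$ is integral. So $\varepsilon=1$.

\emph{Step 4: the sign in \eqref{sigma}.} With the notation \eqref{example},
\[
t(c(y_0))=\tfrac14\alpha^2+\wt{\beta^2}+2\wt{r_0\beta}+\tfrac14f\alpha+\tfrac12e\wedge\alpha .
\]
By \eqref{restriction}, the integral class $s\,t(c(y_0))$ restricts on $Q_i$ to $(\beta\cdot r_i)\ell=\phi(i)\ell$ modulo $2$. Its component in the second summand of \eqref{decomposition} is $\frac14e\alpha+\frac12f\wedge\alpha=\frac12\sigma(w)$, where $w$ is $\alpha'$ or $\alpha''$. By Proposition \ref{H4}, $w$ reduces to the leading term $x_3x_4$ of $\phi$. So $w=\alpha'$, which completes the proof of Proposition \ref{formulas}.

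\emph{Step 5: the space $P$.} The $SL_4(\Z)$--invariants of $P$ have dimension at most $2$, by transitivity on odd points. They are spanned by $\frac18\sum p_\kappa$ and $t(\hat r_0\wedge r_0)$, which are orthogonal and both of square $-\frac{15}8$. By \eqref{Q}, the $P$--component of $sQ_0$ is
\[
\tfrac m8\textstyle\sum p_\kappa+\varepsilon\, t(\hat r_0\wedge r_0),\qquad m^2+\varepsilon^2=1 .
\]
Since $(e,f)=0$, Theorem \ref{rational} gives $\int_{Q_i}sQ_0=-\frac m{64}\sum_{\kappa\text{ odd}}\kappa(i)$. For $i\ne0$ this equals $\pm m/8$, and it is an integer. So $m=0$, $\varepsilon=\pm1$, and each $sQ_i$ is orthogonal to all $Q_j$.

Fix $i$. For $y_k=\frac12a_k+\beta_k\in L_\Q$, put $n_k=\frac12(a_k,f)$, $u_k=\beta_k\cdot r_i$ and $u'_k=\beta_k\cdot r'_i$. Modulo the $Q_j$, we have $t(y^3)=\frac14a^3+3a\wt{\beta^2}$. Hence, by \eqref{restriction},
\[
F(y_1,y_2,y_3):=\int_{Q_i}s\,t(y_1y_2y_3)=\tfrac12n_1n_2n_3+\sum_{\{j,k,l\}=\{1,2,3\}}n_ju_ku'_l .
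\]
The class $t(y_1\theta(y_2))$ is the sum of $t(\beta_1\wedge\beta_2)$ and of an element of $\Lambda\cdot\wedge^2\Lambda_\Q$. The latter space is orthogonal to $sQ_i$. By Lemma \ref{theta}(4) and \eqref{pairings}, we obtain
\begin{equation}\label{key}
\int_{Q_i}s\,t(y_1c(y_2))=\tfrac12F(y_1,y_2,y_2)+F(y_1,y_2,d)+\tfrac\varepsilon2(u_1u_2'-u_1'u_2).
\end{equation}
Take $i=0$, so that $d$ has $(n,u,u')=(-\frac12,2,\frac12)$. Take $y_1\in L$ with $u_1\in\frac12+\Z$, and $y_2=2r_{v_1}\in L$, which has $(n,u,u')=(0,0,1)$. Then \eqref{key} equals $2n_1+\frac12(\varepsilon-1)u_1$. It is an integer, so $\varepsilon=1$.
\end{proof}

We can now prove the main result. The class in its statement is
\begin{equation}\label{eta}
\eta=\sigma(x_1x_2x_3x_4-\xi_1\xi_2\xi_3\xi_4).
\end{equation}

\begin{proof}[Proof of Theorem \ref{integral}]
The absence of torsion is part of Proposition \ref{code}. Item (1) is Proposition \ref{H4}, since $\sigma(P_i)=0$. Item (3) is Poincar\'e duality.

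For (2), let $C'\subset C$ be the image of $M$. If $n_1=n_2=0$, then \eqref{key} equals $-u_1'u_2$. By \eqref{quadrics}, the space $C'$ is therefore spanned by the $\Gamma$--translates of the products of a polynomial of degree at most $2$ in $x$ and one of degree at most $2$ in $\xi$. In particular it is invariant under translations.

The leading terms of the elements of $C'$ include the $36$ monomials of bidegree $(2,2)$. Modulo these, the transformation \eqref{nu} gives
\[
\nu(x_1x_3\xi_1\xi_4)\equiv x_1x_2x_3\xi_4,\quad \nu(x_2x_3\xi_1\xi_3)\equiv x_2\xi_1\xi_3\xi_4,\quad\nu(x_1x_3\xi_1\xi_3)\equiv x_1x_2x_3\xi_3+x_1\xi_1\xi_3\xi_4 .
\]
Permuting the indices, we get $4+4+18$ further independent leading terms. One more is $\nu(x_3x_4\xi_1\xi_2)$, which involves $x_1x_2x_3x_4$. Taking differences of translates gives the cubics in $x$ alone and in $\xi$ alone, so $\RM_3\subset C'$. Hence $\dim C'\ge93+63=156$.

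Let $w=x_1x_2x_3x_4+\xi_1\xi_2\xi_3\xi_4$, taken modulo $2$. It is fixed by $SL_4(\Z)$, and $\nu(w)=w+\omega_\alpha\omega_f$ with $\alpha=x_1x_2$. So the exterior product of the leading term with $w$ is a $\Gamma$--invariant linear form on $C$. It vanishes on the generators of $C'$ but not on $x_1x_2x_3x_4\in C$. Thus $C'$ is its kernel, and $M$ has index $2$ by Proposition \ref{code}.

Let $(a_i)$ be an integral function whose parity is a quartic with leading term $w$. By Lemma \ref{kummer} and Proposition \ref{formulas}(2), the class $\eta-\frac12\sum a_iQ_i$ is integral. The sum over $G$ of a product of two quartics is the exterior product of their leading terms. Therefore
\[
M=\Big\{x\in H^6(X,\Z)\ \Big|\ \int x\eta\in\Z\Big\}.
\]
Choose $x\in H^6(X,\Z)\setminus M$. By unimodularity, the cosets of $M$ in $M^*$ are those of $0$, $\eta$, $x$ and $x+\eta$. We have $\int\eta^2=2$ by \eqref{pairings}, so exactly the last two cosets pair non--integrally with $\eta$. The lattice $H^6(X,\Z)$ is even, because the Wu class $v_6=c_1c_2$ vanishes. So the elements of $x+M$ have even square, while those of $x+\eta+M$ have odd square. This proves (2).
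\end{proof}

Since compact K\"ahler manifolds are formal \cite{DGMS}, Theorem \ref{rational} also determines the rational homotopy type. For instance, we have the following.

\begin{cor}
Let $X$ be of type OG6. A minimal system of generators of $H^*(X,\Q)$ has $8$, $163$ and $240$ elements in degrees $2$, $4$ and $6$. The groups $\pi_2(X),\dots,\pi_5(X)$ have ranks $8,0,163,160$.
\end{cor}
\begin{proof}
The first assertion is contained in Theorem \ref{rational}. There are no relations in degree $4$, and there are $120+8\cdot163+240-1504=160$ in degree $6$. These numbers give the generators of the minimal model up to degree $5$.
\end{proof}

\end{document}
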